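\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{maincor}[main]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\tr}{tr}
\title{Jordan's theorem for association schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Jordan's theorem says that a finite linear group of bounded dimension has an abelian subgroup of bounded index. We extend it to arbitrary association schemes. A scheme with a faithful spherical representation in $\C^m$ has a closed subset of index at most $2^{O(m^9)}$ whose block scheme is the orbital scheme of a group $A\rtimes H$, with $A$ abelian and $H\le S_m$. We assume no commutativity, no polynomial structure and no automorphisms. As a consequence, for every $m$ we classify the primitive association schemes with a multiplicity $m$, up to finitely many exceptions. We also obtain a higher-rank form of the dual Bannai--Ito conjecture, valid for all multivariate $Q$-polynomial schemes.
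\end{abstract}

\section{Introduction}

Which association schemes have an eigenspace of a given dimension $m$? For polynomial schemes the answer is a finiteness theorem. Fix $m\ge3$. Godsil \cite{Go} proved that, apart from complete multipartite graphs, only finitely many distance-regular graphs have an eigenvalue of multiplicity $m$. Martin and Williford \cite{MW} proved that only finitely many $Q$-polynomial schemes have first multiplicity $m$. The latter result is the dual of the Bannai--Ito conjecture, which was proved in \cite{BDKM}.

The theory of multivariate polynomial schemes \cite{BKZZ,HK} calls for a version in higher rank. There finiteness fails, as products of polygons show, so one needs a structure theorem. Higashitani and Kurihara \cite{HK} describe how a multivariate polynomial scheme decomposes along a given closed subset, and they propose studying Schurity through block and quotient schemes. We show that bounded dimension forces such a decomposition, with a bounded quotient and an explicit Schurian block.

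Beyond the univariate polynomial case, the best previous results known to us are the following.
\begin{itemize}
\item Bannai and Bannai \cite{BB} proved that $K_4$ is the only primitive symmetric scheme with a multiplicity $3$. Further classifications for multiplicity $3$ are in \cite{BZ,DKP}.
\item For primitive schemes, Evdokimov and Ponomarenko \cite{EP} bounded the \emph{smallest} nontrivial valency in terms of the multiplicities.
\item The absolute bound \cite{BI} bounds the order of a primitive symmetric scheme in terms of a multiplicity and the number of classes. Hanaki and Ponomarenko \cite{HP} replaced the number of classes by arithmetic data. They deduced finiteness for rational primitive schemes of bounded multiplicity whose order and valencies are prime to a fixed prime.
\item Muzychuk and Ponomarenko \cite{MP} proved that pseudocyclic schemes of fixed valency and large order come from Frobenius groups.
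\end{itemize}

\subsection*{Results}

A \emph{scheme} is a finite set $X$ with a surjective colouring $c\colon X\times X\to\mathcal I$ such that the diagonal is a colour class, $c(x,y)$ determines $c(y,x)$, and the \emph{intersection number} $|\{z: c(x,z)=i,\ c(z,y)=j\}|$ depends only on $i$, $j$ and $c(x,y)$. We do not assume commutativity.

A \emph{parabolic} (equivalently, a closed subset) is an equivalence relation that is a union of colour classes. Its classes are its \emph{blocks}, and their number is its \emph{index}. Each block is a scheme under the restricted colouring. A scheme is \emph{primitive} if its only parabolics are the diagonal and $X\times X$. It is \emph{Schurian} if it is the \emph{orbital scheme} of a transitive group, that is, if the colour classes are the orbits of the group on pairs.

A \emph{faithful representation} of $X$ in $\C^m$ is an injection of $X$ into the unit sphere such that the inner product of two points depends only on their colour.

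Let $H\le S_s$, and let $A$ be a finite subgroup of $(\C^\times)^s$ that is invariant under the coordinate permutations in $H$. We call the orbital scheme of $A\rtimes H$ acting on $A$ a \emph{monomial scheme of degree $s$}. It is a commutative translation scheme, and $a\mapsto a/\sqrt s$ is a faithful representation in $\C^s$. Polygons are monomial of degree $2$. Put
\[
J(m)=2^{10^7m^9}.
\]

\begin{main}\label{A}
Every scheme with a faithful representation in $\C^m$ has a parabolic of index at most $J(m)$ whose blocks are all isomorphic to one monomial scheme of degree at most $m$. In any scheme with the same intersection numbers, the blocks of the corresponding parabolic are isomorphic to that same monomial scheme.
\end{main}

For a regular orbit of a finite subgroup of $U(m)$, this is Jordan's theorem. We use Jordan's theorem once, at the very end. The main work is to produce a group in the first place.

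The \emph{multiplicities} of a scheme are the ranks of the minimal orthogonal projections in its complex adjacency algebra. A multiplicity is \emph{nontrivial} if the projection is not the one onto the constants. For commutative schemes these are the usual numbers $m_j$.

\begin{main}\label{B}
Let $n>J(m)$. The primitive schemes of order $n$ with a nontrivial multiplicity $m$ are exactly the orbital schemes of the affine groups $\F_p^a\rtimes H$, where $p$ is prime, $p^a=n$, and $H\le GL_a(p)$ is irreducible and has an orbit of length $m$ on the nonzero vectors of the dual space. Here $a\le m$ and $H$ embeds in $S_m$. Each of these schemes is determined up to isomorphism by its intersection numbers.
\end{main}

The threshold has to be at least exponential. The Hamming scheme $H(d,6)$ is primitive, has a multiplicity $5d$, and has order $6^d$, which is not a prime power. We have not tried to optimize the exponent $9$.

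\begin{maincor}\label{C}
\begin{enumerate}
\item[(a)] In a primitive scheme with a nontrivial multiplicity $m$, all valencies and all multiplicities are at most $J(m)$.
\item[(b)] If a primitive scheme of order $n$ is non-Schurian, or noncommutative, or $n$ is not a prime power, then every nontrivial multiplicity is at least $(10^{-7}\log_2n)^{1/9}$.
\item[(c)] The number of primitive symmetric schemes with a nontrivial multiplicity $m$ is finite if and only if $m$ is odd.
\end{enumerate}
\end{maincor}

In an $\ell$-variate $Q$-polynomial scheme \cite{BKZZ,HK}, every primitive idempotent is an entrywise polynomial in $\ell$ distinguished ones, $E_{\epsilon_1},\dots,E_{\epsilon_\ell}$. The next result is the higher-rank counterpart of the Martin--Williford theorem, with monomial schemes in the role of the polygons.

\begin{maincor}\label{D}
Let $X$ be $\ell$-variate $Q$-polynomial with respect to some monomial order, and let $m=\sum_i\operatorname{rank}E_{\epsilon_i}$. Then $X$ has a closed subset whose quotient scheme has at most $J(m)$ points and whose block scheme is monomial of degree at most $m$.
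\end{maincor}

There is also a consequence on the metric side. Let $b,\gamma\ge1$. Following \cite{DS}, a connected graph of order $n$ and diameter $D$ has \emph{$(b,\gamma)$-moderate growth} if its balls of radius $r$ have at least $b^{-1}(r/D)^\gamma n$ points for $r=1,\dots,D$.

\begin{maincor}\label{E}
There are $m_0$ and $D_0$, depending only on $b$ and $\gamma$, with the following property. Suppose that the undirected graph of some colour of a primitive scheme has $(b,\gamma)$-moderate growth and diameter at least $D_0$. Then the scheme is one of the affine schemes of Theorem~\ref{B}, with $m\le m_0$.
\end{maincor}

\subsection*{Method and credits}

Suppose that one point $z$ sees all points of a neighbourhood of $x$ in different colours. Then the intersection numbers force local isomorphisms everywhere. This idea comes from the Schurity and separability criteria of \cite{MP,Po}, which assume that the valencies and indistinguishing numbers are small. We have neither assumption.

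To find $z$, we pass to a dense linear section $Z$ of $X$ all of whose proper linear sections are sparse, in the spirit of Larsen and Pink \cite{LP}. The set $Z$ need not respect the scheme. However, the Hilbert function of the ideal of $X$ and a Christoffel--Darboux commutator show that $Z$ is almost invariant under many colours (Section~\ref{s:metric}). For such colours we can construct isomorphisms (Section~\ref{s:iso}). We then use them to build Schurian blocks of larger and larger dimension (Section~\ref{s:ind}).

We also use three familiar devices: the kissing number bound for nearest neighbours (compare \cite{BB,MW}), the choice of a doubling scale by pigeonhole, and the stabilization of the spans of balls, as in the local theorem for regular point systems \cite{DDSG}.

\section{Preliminaries}

Until Section~\ref{s:final}, $X$ is a scheme of order $n$ whose points are distinct unit vectors spanning $\R^m$, and $\langle x,y\rangle$ depends only on $c(x,y)$. The norm of a matrix is its Hilbert--Schmidt norm unless stated otherwise.

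A \emph{relation} always means a union of colour classes. For a relation $R$, put $R(x)=\{y:(x,y)\in R\}$. The \emph{valency} $k(R)=|R(x)|$ does not depend on $x$ and equals $k(R^{\mathsf T})$. We write $k_i$ for the valency of colour $i$. The composite $RS$ of two relations is a relation, its colours are determined by the intersection numbers, and $k(RS)\le k(R)k(S)$. The equivalence relation generated by a relation is a parabolic.

A real matrix indexed by $X$ is \emph{invariant} if its $(x,y)$ entry depends only on $c(x,y)$. The invariant matrices form an algebra closed under transposition and under the entrywise product $\circ$. It contains the Gram matrix $\Gamma$ of $X$.

A \emph{twin} of $X$ is a scheme $X'$ with the same colours and the same intersection numbers; $X$ is a twin of itself. We use the same letter for corresponding relations of $X$ and $X'$. Matching colours gives an isomorphism between the algebras of invariant matrices that preserves transposes and traces. The image of $\Gamma$ is therefore symmetric and has the same spectrum as $\Gamma$. So we may realize $X'$ in $\R^m$ with the same inner product for each colour, and we always do so. A colour-preserving map from $Y\subseteq X$ into $X'$ preserves inner products. Hence it extends uniquely to a linear isometry on $\spn Y$.

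For a parabolic $T$, let $V_x=\spn T(x)$, and let $\pi_x$ be the orthogonal projection onto $V_x$.

\begin{lem}\label{l:proj}
The number $\dim T:=\dim V_x$ does not depend on $x$, and $\|\pi_x-\pi_y\|$ depends only on $c(x,y)$.
\end{lem}
\begin{proof}
Let $A_T$ be the $01$-matrix of $T$. The symmetric matrix $\Gamma\circ A_T$ is block diagonal, and its diagonal blocks are the Gram matrices of the blocks of $T$. Its Moore--Penrose inverse $W$ is a polynomial in it, so $W$ is invariant. We have $\pi_x=\sum_{u,v\in T(x)}W_{uv}\,uv^{\mathsf T}$. Hence
\[
\tr(\pi_x\pi_y)=\sum_{u\in T(x),\,v\in T(y)}(W\Gamma)_{uv}(W\Gamma)_{vu}
=\bigl(A_T\,((W\Gamma)\circ(\Gamma W))\,A_T\bigr)_{xy},
\]
which depends only on $c(x,y)$. Both claims follow.
\end{proof}

\begin{lem}\label{l:profile}
Let $R$ be a nonempty relation and $C$ a colour class. The points of $C(x)$ have at most $k(R)^m$ distinct orthogonal projections to $\spn R(x)$.
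\end{lem}
\begin{proof}
The set $\{\langle y,u\rangle:u\in R(x)\}$ has at most $k(R)$ elements. By the definition of a scheme, it is the same for all $y\in C(x)$. The projection of $y$ is determined by the inner products of $y$ with a basis chosen from $R(x)$.
\end{proof}

Call a parabolic $T$ \emph{extendable} if the following holds. For every $(x,y)\in T$ and every pair $(x',y')$ of the same colour in a twin of $X$, there is a colour-preserving bijection $T(x)\to T(x')$ with $x\mapsto x'$ and $y\mapsto y'$. Thus if $X\times X$ is extendable, then $X$ is Schurian and is isomorphic to all its twins. The heart of the paper is the following statement, which is proved in Sections~\ref{s:metric}--\ref{s:ind}.

\begin{prop}\label{p:core}
Put $B(m)=2^{10^4m^8}$. If every parabolic of index at most $B(m)$ has dimension $m$, then $X\times X$ is extendable.
\end{prop}

We use the constants
\[
\kappa=2^{9m^2},\qquad \Lambda=\kappa^{3m^3},\qquad M=\Lambda^{3m}=2^{81m^6}.
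\]

\section{An invariant metric}\label{s:metric}

Choose a subspace $U\subseteq\R^m$ of least dimension such that
\[
|X\cap U|\ge M^{-6(m-\dim U)}\,n .
\]
The space $\R^m$ satisfies this inequality, so $U$ exists. Put $Z=X\cap U$ and $\mu=|Z|/n\ge M^{-6m}$. By minimality,
\begin{equation}\label{e:sparse}
|Z\cap U'|<M^{-6}|Z|\quad\text{for every hyperplane $U'$ of $U$.}
\end{equation}
For a colour $i$, define $d_i\ge0$ by
\[
d_i^2=\frac{|\{(x,y): x\in Z,\ y\notin Z,\ c(x,y)=i\}|}{k_i|Z|},
\]
and put $d(x,y)=d_{c(x,y)}$. Thus $d_i^2$ is the probability that a random step of colour $i$ from a random point of $Z$ leaves $Z$.

\begin{lem}
The function $d$ is a pseudometric on $X$.
\end{lem}
\begin{proof}
Let $P$ be the orthogonal projection of the matrix $1_Z1_Z^{\mathsf T}$ to the space of invariant matrices. Then $P$ is symmetric and $P_{xy}=\mu(1-d(x,y)^2)$. The spectral projection $Q$ of $P$ for its negative eigenvalues is invariant, so $\tr(PQ)=1_Z^{\mathsf T}Q1_Z\ge0$. This forces $Q=0$. Hence $P/(2\mu)$ is the Gram matrix of a family of vectors, and their distances are the numbers $d(x,y)$.
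\end{proof}

Let $\beta(\sigma)=\sum_{i:\,d_i\le\sigma}k_i$. This is the size of every closed $d$-ball of radius $\sigma$.

\begin{lem}\label{l:ball}
For $0<\sigma\le1$ we have $\beta(\sigma)\ge n\,(\mu\sigma^2/6m)^m$.
\end{lem}
\begin{proof}
Let $\mathcal P_t\subseteq\R^X$ consist of the restrictions of polynomials of degree at most $t$, and put $h(t)=\dim\mathcal P_t\le(t+1)^m$. Fix $t=\lceil m/(\mu\sigma^2)\rceil$.

Take a graded monomial order. Let $\mathcal D_t$ be the set of exponents of the standard monomials of degree at most $t$ for the vanishing ideal of $X$. It has $h(t)$ elements and is closed under decreasing a coordinate. Therefore
\begin{align*}
t\,h(t)&=\sum_{\alpha\in\mathcal D_t}\Bigl(t-|\alpha|+\sum_{j=1}^m\alpha_j\Bigr)\\
&\le\sum_{\alpha\in\mathcal D_{t-1}}\Bigl(t-|\alpha|+\sum_{j=1}^m(\alpha_j+1)\Bigr)=(t+m)\,h(t-1).
\end{align*}
Writing $h=h(t)$, we get $h-h(t-1)\le mh/t$.

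Let $\Pi$ be the orthogonal projection onto $\mathcal P_t$. We have $(1+\langle x,y\rangle)^t=\sum_{|\alpha|\le t}c_\alpha x^\alpha y^\alpha$ with all $c_\alpha>0$, so the symmetric invariant matrix with these entries has column space $\mathcal P_t$. Hence $\Pi$ is invariant. In particular $\Pi_{xx}=h/n$, $|\Pi_{xy}|\le h/n$ and $\sum_y\Pi_{xy}^2=h/n$.

Choose a linear form $f$ whose zero set in $X$ is exactly $Z$ (take $f=0$ if $U=\R^m$). Let $\Phi$ be the diagonal matrix of multiplication by $f$. The matrix $(I-\Pi)\Phi\Pi$ kills $\mathcal P_{t-1}$ and $\mathcal P_t^\perp$, so its rank is at most $mh/t$. Thus
\[
\Phi\Pi-\Pi\Phi=(I-\Pi)\Phi\Pi-\bigl((I-\Pi)\Phi\Pi\bigr)^{\mathsf T}
\]
has rank at most $2mh/t$. For $x\notin Z$ and $y\in Z$, its $(x,y)$ entry is $f(x)\Pi_{xy}$, and $f(x)\neq0$. So the submatrix of $\Pi$ on $(X\setminus Z)\times Z$ has rank at most $2mh/t$. It is also a submatrix of $\Pi-\frac12I$, so its operator norm is at most $\frac12$. Since $\Pi$ is symmetric, we obtain
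\begin{equation}\label{e:CD}
\sum_{x\in Z,\ y\notin Z}\Pi_{xy}^2\le\frac{mh}{2t}.
\end{equation}

Let $\Pi_i$ be the entry of $\Pi$ on colour $i$, and put $q_i=nk_i\Pi_i^2/h$. Then $\sum_iq_i=1$ and $q_i\le k_ih/n$. The left side of \eqref{e:CD} equals $\mu h\sum_iq_id_i^2$, so $\sum_iq_id_i^2\le\sigma^2/2$. By Markov's inequality,
\[
\frac12\le\sum_{i:\,d_i\le\sigma}q_i\le\frac{h\,\beta(\sigma)}n .
\]
The lemma follows because $h\le(t+1)^m\le(3m/(\mu\sigma^2))^m$.
\end{proof}

\begin{lem}\label{l:scale}
There is $\rho$ with $0<\rho\le M^{-3}$ such that
\begin{enumerate}
\item[(a)] every $d$-ball of radius $\rho$ is covered by at most $128^m$ sets of $d$-diameter at most $\rho$;
\item[(b)] $X$ is covered by at most $64^mM^{91m^2}$ sets of $d$-diameter at most $\rho$.
\end{enumerate}
\end{lem}
\begin{proof}
Put $\sigma_j=M^{-3}8^{-j}$ and $\theta=M^{-13m}$. Lemma~\ref{l:ball} gives $\beta(\sigma_j)\ge n(\theta\,64^{-j})^m$. Let $j\ge0$ be least such that $\beta(\sigma_j)\le128^m\beta(\sigma_{j+1})$; it exists because $\beta\ge1$. By minimality $\beta(\sigma_j)\le128^{-jm}n$, and so $2^j\le1/\theta$. Put $\rho=\sigma_j/2$. Then
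\[
\beta(2\rho)\le128^m\beta(\rho/4)\qquad\text{and}\qquad\beta(\rho/4)\ge n(\theta^7/64)^m .
\]
In the set to be covered, take a maximal family of points at mutual distances greater than $\rho/2$. The balls of radius $\rho/2$ about these points cover the set, and the balls of radius $\rho/4$ are disjoint. So the family has at most $\beta(2\rho)/\beta(\rho/4)$ members in case (a), and at most $n/\beta(\rho/4)$ in case (b).
\end{proof}

Fix this $\rho$. The \emph{width} $w(R)$ of a relation $R$ is the maximum of $d$ on $R$. We have $w(RS)\le w(R)+w(S)$. Counting the pairs of $R$ that leave $Z$ gives
\begin{equation}\label{e:leak}
|\{x\in Z:R(x)\not\subseteq Z\}|\le k(R)\,w(R)^2\,|Z|.
\end{equation}
Since $Z=X\cap U$, any point of $X$ in the span of a subset of $Z$ lies in $Z$. Hence \eqref{e:leak} implies, for relations $R$ and $R'$:
\begin{equation}\label{e:span}
\text{if $R'(x)\subseteq\spn R(x)$ for all $x$, then } w(R')\le\sqrt{k(R)}\;w(R).
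\end{equation}

\section{Constructing isomorphisms}\label{s:iso}

\begin{lem}\label{l:local}
Let $N$ be a reflexive symmetric relation with $k(N)\le M$ and $w(N)\le M^{-2}$. Let $(x,y)\in N$, and let $(x',y')$ be a pair of the same colour in a twin $X'$. Then there is a colour-preserving bijection $N(x)\to N(x')$ with $x\mapsto x'$ and $y\mapsto y'$.
\end{lem}
\begin{proof}
We have $k(N^3)w(N^3)^2\le9/M<1$. By \eqref{e:leak} there is $x_0\in Z$ with $N^3(x_0)\subseteq Z$. For distinct $u,v\in N^3(x_0)$, the space $U\cap(u-v)^\perp$ is a hyperplane of $U$. There are fewer than $M^6$ such hyperplanes, so by \eqref{e:sparse} some $z_0\in Z$ lies on none of them. Then $c(z_0,\cdot)$ is injective on $N^3(x_0)$.

Put $i=c(z_0,x_0)$. This injectivity can be read off from the intersection numbers belonging to $i$. Hence:
\begin{equation}\label{e:sep}
\text{if $z'\in X'$ and $c(z',x')=i$, then $c(z',\cdot)$ is injective on $N^3(x')$.}
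\end{equation}

Choose $z\in X$ with $c(z,x)=i$. Since $c(x,y)=c(x',y')$, there is $z'\in X'$ with $c(z',x')=i$ and $c(z',y')=c(z,y)$. Since $c(z,x)=c(z',x')$, for each $u\in N(x)$ there is $u'\in X'$ with
\[
c(x',u')=c(x,u),\qquad c(z',u')=c(z,u).
\]
This $u'$ lies in $N(x')$ and is unique by \eqref{e:sep}. The map $u\mapsto u'$ sends $x$ to $x'$ and $y$ to $y'$.

Let $u,v\in N(x)$. Since $c(z,u)=c(z',u')$, there is $v''\in X'$ with $c(u',v'')=c(u,v)$ and $c(z',v'')=c(z,v)$. As $(u,v)\in N^2$, we have $v''\in N^3(x')$. So $v''=v'$ by \eqref{e:sep}. Thus the map preserves colours. It is therefore injective, and it is onto because $|N(x)|=|N(x')|$.
\end{proof}

\begin{lem}\label{l:global}
Let $T$ be a parabolic with $w(T)\le M^{-2}$. Suppose that $L\subseteq T$ is a reflexive symmetric relation with $k(L)\le\Lambda$ and $\spn L(x)=\spn T(x)$ for all $x$. Then $T$ is extendable.
\end{lem}
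\begin{proof}
By Lemma~\ref{l:profile}, every colour in $T$ has valency at most $\Lambda^m$. Fix $(x,y)\in T$ and a pair $(x',y')$ of the same colour in a twin $X'$.

A \emph{candidate} is a linear isometry $g\colon V_x\to\R^m$ with $gx=x'$ that maps $L(x)$ onto $L(x')$. It is determined by the images of a basis chosen from $L(x)$, so there are at most $\Lambda^m$ candidates. It suffices to find a candidate that sends $y$ to $y'$ and maps $T(x)$ into $X'$ preserving colours. The image of $T(x)$ is then $T(x')$, by counting.

Suppose there is none. Then for every candidate $g$ with $gy=y'$ we can choose \emph{witnesses} $u_g,v_g\in T(x)$ such that either $gu_g\notin X'$, or both images lie in $X'$ and $c(gu_g,gv_g)\ne c(u_g,v_g)$. Let $N\subseteq T$ be the union of $L$, the colour classes of $(x,y)$ and of all $(x,u_g)$ and $(x,v_g)$, and their transposes. Then
\[
k(N)\le\Lambda+2(2\Lambda^m+1)\Lambda^m\le M .
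\]
Lemma~\ref{l:local} gives a colour-preserving bijection $N(x)\to N(x')$ with $x\mapsto x'$ and $y\mapsto y'$. Its linear extension is a candidate $g$ with $gy=y'$. But $u_g,v_g\in N(x)$, which contradicts the choice of the witnesses.
\end{proof}

\section{Proof of Proposition \ref{p:core}}\label{s:ind}

Assume that every parabolic of index at most $B(m)$ has dimension $m$. Call a parabolic $T$ of dimension $r$ \emph{good} if
\begin{enumerate}
\item[(G1)] $T$ is generated by at most $r-1$ colour classes;
\item[(G2)] $w(T)\le\rho\Lambda^{r-1}$;
\item[(G3)] $T$ is extendable;
\item[(G4)] for every $x$, the group of colour-preserving permutations of $T(x)$ that fix $x$ has order at most $\kappa^{r-1}$.
\end{enumerate}
The diagonal is good, with $r=1$. Note that $\rho\Lambda^m\le M^{-2}$. This will verify the width hypotheses whenever we apply Lemmas~\ref{l:local} and~\ref{l:global}.

\begin{lem}\label{l:frame}
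A good parabolic $T$ is generated by a reflexive symmetric relation $F$ such that $k(F)\le\kappa^m$ and $\spn F(x)=\spn T(x)$ for all $x$.
\end{lem}
\begin{proof}
By (G3) and (G4), every colour in $T$ has valency at most $\kappa^{r-1}$. Extend a point $x_1$ to a basis $x_1,\dots,x_r\in T(x_1)$ of $V_{x_1}$. Let $F$ be the union of the diagonal, the colour classes in (G1), the colour classes of the pairs $(x_1,x_j)$, and all their transposes. Then $k(F)\le4m\kappa^{r-1}\le\kappa^m$. The spanning property holds at $x_1$, and hence at every point by (G3).
\end{proof}

\begin{lem}\label{l:step}
If $T$ is good of dimension $r<m$, then there is a good parabolic of larger dimension.
\end{lem}
\begin{proof}
The symbols $V_x$ and $\pi_x$ refer to $T$ throughout. Take $F$ from Lemma~\ref{l:frame}.

\medskip\noindent\emph{Step 1: a new colour.}
By Lemma~\ref{l:proj}, the pairs $(x,y)$ with $d(x,y)\le\rho$ and $\|\pi_x-\pi_y\|<1$ form a relation. Let $T^*$ be the parabolic it generates. Pick one point in each block of $T^*$. If several of these points lie in one set of $d$-diameter at most $\rho$, then their projections $\pi_x$ are at mutual distances at least $1$. These projections lie in a ball of radius $\sqrt m$ in $\R^{m^2}$, so by comparing volumes there are at most $(1+2\sqrt m)^{m^2}$ of them. By Lemma~\ref{l:scale}(b), the index of $T^*$ is at most
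\[
(1+2\sqrt m)^{m^2}\,64^mM^{91m^2}\le M^{92m^2}\le B(m).
\]
Hence $\dim T^*=m>r$. So $V_x$ is not constant on a block of $T^*$, and
\[
\delta=\min\{\|\pi_x-\pi_y\|: d(x,y)\le\rho,\ V_x\ne V_y\}
\]
exists and satisfies $0<\delta<1$. Let $C$ be a colour class attaining this minimum, and put $S=C\cup C^{\mathsf T}$. Then $w(S)\le\rho$, and we claim:
\begin{enumerate}
\item[(S1)] if $(x,y)\in S$, then $\pi_x$ is injective on $V_y$;
\item[(S2)] for every $x$, there are at most $\kappa$ distinct spaces $V_y$ with $y\in S(x)$.
\end{enumerate}
For (S1), note that $\|v-\pi_xv\|=\|(\pi_y-\pi_x)v\|\le\delta\|v\|$ for $v\in V_y$. For (S2), use Lemma~\ref{l:scale}(a) to split $S(x)$ into at most $128^m$ sets of $d$-diameter at most $\rho$. Within one of these sets, the distinct projections $\pi_y$ are at distance $\delta$ from $\pi_x$ and at mutual distances at least $\delta$. So there are at most $3^{m^2}$ of them, and $128^m3^{m^2}\le\kappa$.

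\medskip\noindent\emph{Step 2: a spanning relation.}
Since $y\in V_y$, (S1) shows that a point $y\in S(x)$ is determined by $V_y$ and $\pi_xy$. By (S2) and Lemma~\ref{l:profile}, $k(S)\le2\kappa\,k(F)^m$. Put $R=F\cup S$ and $L=R^m$. Then
\[
k(R)\le3\kappa^{m^2+1}\le\kappa^{3m^2},\qquad k(L)\le\Lambda,\qquad w(L)\le m\rho\Lambda^{r-1}.
\]
Let $T^+\supseteq T$ be the parabolic generated by $R$, and put $r^+=\dim T^+$. For $(x,y)\in S$, the space $\spn T^+(x)$ contains the distinct $r$-dimensional spaces $V_x$ and $V_y$. So $r^+>r$, and $T^+$ satisfies (G1).

Apply Lemma~\ref{l:local} to $L$ and to diagonal pairs of $X$. It shows that $r_j=\dim\spn R^j(x)$ does not depend on $x$, for $0\le j\le m$. Since $1=r_0\le\dots\le r_m\le m$, we have $r_j=r_{j+1}$ for some $j<m$. For this $j$ and any $y\in R(x)$,
\[
\spn R^j(y)\subseteq\spn R^{j+1}(x)=\spn R^j(x),
\]
and the two ends have the same dimension. So $\spn R^j(x)$ is constant on each block of $T^+$, and therefore contains that block. It follows that $\spn L(x)=\spn T^+(x)$ for all $x$.

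Now \eqref{e:span} gives $w(T^+)\le\sqrt\Lambda\,m\rho\Lambda^{r-1}\le\rho\Lambda^r$. This proves (G2) for $T^+$, and Lemma~\ref{l:global} gives (G3).

\medskip\noindent\emph{Step 3: the stabilizer.}
Let $H$ be the group of colour-preserving permutations of $T^+(x)$ that fix $x$. It acts faithfully and orthogonally on $\spn T^+(x)$, and $gV_y=V_{gy}$ for $g\in H$ and $y\in T^+(x)$. By (G4) for $T$, the subgroup $H_0$ that fixes $V_x$ pointwise has index at most $\kappa^{r-1}$.

We claim that every nontrivial subgroup $H_1\le H_0$ has a subgroup of index at most $\kappa$ with a strictly larger fixed space. Let $W$ be the fixed space of $H_1$, and put
\[
Y=\{y\in T^+(x):V_y\subseteq W\}.
\]
This set is a union of blocks of $T$ and contains $x$. It is not all of $T^+(x)$, since $H_1\ne1$. As $T$ and $S$ generate $T^+$, there is $(y,u)\in S$ with $y\in Y$ and $u\notin Y$. The group $H_1$ fixes $y$. By (S2), the setwise stabilizer $H_2$ of $V_u$ in $H_1$ has index at most $\kappa$. Every $g\in H_2$ is orthogonal and fixes $V_y$ pointwise, so $\pi_ygv=\pi_yv$ for all $v\in V_u$. By (S1), $gv=v$. Thus $H_2$ fixes $W+V_u$ pointwise, which proves the claim.

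The fixed space of $H_0$ has dimension at least $r$, so we reach the trivial group after at most $r^+-r$ applications of the claim. Hence $|H|\le\kappa^{r-1}\kappa^{r^+-r}=\kappa^{r^+-1}$. This is (G4) for $T^+$.
\end{proof}

By Lemma~\ref{l:step} there is a good parabolic of dimension $m$. The relation $F$ of Lemma~\ref{l:frame} then satisfies $\spn F(x)=\R^m$ for all $x$. By \eqref{e:span},
\[
w(X\times X)\le\kappa^{m/2}\rho\Lambda^{m-1}\le M^{-2}.
\]
Lemma~\ref{l:global}, with $L=F$, shows that $X\times X$ is extendable. This proves Proposition~\ref{p:core}.\qed

\section{Proofs of the main results}\label{s:final}

We use Jordan's theorem with Schur's bound \cite[\S36]{CR}: every finite subgroup of $GL_m(\C)$ has a normal abelian subgroup of index at most $j(m)=(\sqrt{8m}+1)^{2m^2}$.

\begin{proof}[Proof of Theorem \ref{A}]
Identify $X$ with its image in $\C^m=\R^{2m}$. The real inner product also depends only on the colour, so the preceding sections apply in the real span of $X$. Put $B=B(2m)$. Among the parabolics $T$ of index at most $B^{2m-\dim T}$, choose one of least dimension $r$. (The parabolic $X\times X$ is one of them.)

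Let $Y$ be a block of $T$, regarded as a scheme spanning $\R^r$. The colours of a parabolic of $Y$ define a parabolic of $X$ of the same dimension, and the index is multiplied by the index of $T$. By the choice of $T$, every parabolic of $Y$ of index at most $B$ therefore has dimension $r$. Since $B(r)\le B$, Proposition~\ref{p:core} applies to $Y$. So $Y$ is the orbital scheme of its group $G$ of colour-preserving permutations. Every block of $T$, in $X$ or in a twin of $X$, is a twin of $Y$. Hence it is isomorphic to $Y$ by a colour-preserving map.

The group $G$ preserves Hermitian inner products, so it acts faithfully and linearly on the complex span of $Y$. Let $K$ be a normal abelian subgroup of $G$ of index at most $j(m)$. The orbits of $K$ form a $G$-invariant equivalence relation on $Y$. As $Y$ is the orbital scheme of $G$, this is a parabolic of $Y$, of index at most $j(m)$. Its colours define a parabolic of $X$ of index at most
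\[
B^{2m}j(m)=2^{512\cdot10^4m^9}j(m)\le J(m).
\]
All blocks of this parabolic, in $X$ or in a twin, are isomorphic to a single orbit $Kx\subseteq Y$. An element of $G$ that takes one point of $Kx$ to another lies in $KG_x$. So $Kx$ is the orbital scheme of $KG_x$.

Write $x=x_1+\dots+x_s$, where the $x_i$ are nonzero eigenvectors of $K$ belonging to distinct characters $\chi_1,\dots,\chi_s$. Then $s\le m$, and
\[
Kx=\Bigl\{\sum_ia_ix_i: a\in A\Bigr\},\qquad
A=\{(\chi_1(g),\dots,\chi_s(g)):g\in K\}\le(\C^\times)^s .
\]
In these coordinates $K$ acts by the translations of $A$. The group $G_x$ normalizes $K$ and fixes $x$, so it permutes the vectors $x_i$. It therefore acts on $A$ through a group $H\le S_s$ of coordinate permutations. Thus $Kx$ is the monomial scheme of $A\rtimes H$.
\end{proof}

Let $E$ be an orthogonal projection of rank $m$ in the complex adjacency algebra. Its normalized columns $u_x=\sqrt{n/m}\,Ee_x$ are unit vectors in an $m$-dimensional space, and their inner products depend only on the colour. Hence $\{(x,y):u_x=u_y\}$ is a parabolic.

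\begin{proof}[Proof of Theorem \ref{B}]
Let $E$ afford the nontrivial multiplicity $m$. Its columns are not all equal, so by primitivity they are distinct. Thus Theorem~\ref{A} applies. The parabolic it provides is not the diagonal, since $n>J(m)$, so it is $X\times X$. Hence $X$ is the orbital scheme of some $A\rtimes H$ with $A$ abelian, and $X$ is isomorphic to all its twins. We may assume that $H$ acts faithfully on $A$. The cosets of an $H$-invariant subgroup of $A$ form a parabolic. So $A\cong\F_p^a$ and $H$ is irreducible.

Conversely, the orbital scheme of $\F_p^a\rtimes H$ is primitive whenever $H$ is irreducible. Its eigenspaces are spanned by the $H$-orbits of characters of $\F_p^a$. So its nontrivial multiplicities are the lengths of the $H$-orbits on the nonzero vectors of the dual space. An orbit of length $m$ spans the dual space, by irreducibility. Hence $a\le m$, and $H$ acts faithfully on this orbit.
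\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
If $n>J(m)$, then all valencies and multiplicities are at most $|H|\le m!$. Otherwise they are at most $n\le J(m)$. This proves (a), and (b) is immediate from Theorem~\ref{B}.

For (c), let $X$ be primitive and symmetric with a nontrivial multiplicity $m$, and suppose that $n>J(m)$. Then $p\ge n^{1/m}>2$. The eigenspaces of a symmetric scheme are closed under complex conjugation, so every $H$-orbit of characters is closed under inversion. As $p$ is odd, $m$ is even. Conversely, let $m$ be even. For each prime $p\equiv1\pmod m$, the subgroup of order $m$ in $\F_p^\times$ gives a primitive symmetric scheme with a multiplicity $m$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{D}]
Put $E=\sum_iE_{\epsilon_i}$, and suppose that $Ee_x=Ee_y$. Multiplying by $E_{\epsilon_i}$ shows that $(E_{\epsilon_i})_{xy}=(E_{\epsilon_i})_{xx}$ for all $i$. The identity matrix is an entrywise polynomial in the $E_{\epsilon_i}$, so $I_{xy}=I_{xx}$ and $x=y$. Thus $E$ gives a faithful representation in $\C^m$, and Theorem~\ref{A} applies.
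\end{proof}

\begin{proof}[Proof of Corollary \ref{E}]
Put $\delta=b^{-1}8^{-\gamma}$, $m_0=\lceil4b(4/\delta)^\gamma\rceil$ and $D_0=\max\{2/\delta,J(m_0)\}$. Let $R=C\cup C^{\mathsf T}$ be the graph, $A_R$ its adjacency matrix, and $D\ge D_0$ its diameter. For real $r\in[1,D]$, a ball of radius $r$ has at least $b^{-1}(r/2D)^\gamma n$ points.

Let $\lambda$ be the least positive eigenvalue of $I-A_R/k(R)$. Take points $x_0,x_1$ at distance $D$, and let $f$ be the graph distance from $x_0$. The balls of radius $D/4$ about $x_0$ and $x_1$ each have at least $\delta n$ points, and the values of $f$ on them differ by at least $D/2$. By the Rayleigh principle,
\[
\lambda\le\frac{\mathbb E_{(x,y)\in R}\,(f(x)-f(y))^2}{\mathbb E_{(x,y)\in X\times X}\,(f(x)-f(y))^2}\le\frac{2}{(\delta D)^2}.
\]

Choose a minimal orthogonal projection $E$ of the complex adjacency algebra whose image lies in the $\lambda$-eigenspace. Its rank $m$ is a nontrivial multiplicity. The real part of $\langle u_x,u_y\rangle$ is constant on $R$, and computing $\tr(A_RE)$ shows that it equals $1-\lambda$. So $\|u_x-u_y\|=\sqrt{2\lambda}\le2/(\delta D)$ for adjacent $x$ and $y$. If $x$ and $y$ are at graph distance at most $\delta D/2$, it follows that $\|u_x-u_y\|\le1$, and hence $|\langle u_x,u_y\rangle|\ge\frac12$. Therefore
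\[
\frac nm=\sum_y|\langle u_x,u_y\rangle|^2\ge\frac{n}{4b}\Bigl(\frac\delta4\Bigr)^{\gamma}.
\]
Thus $m\le m_0$. Since $n>D\ge J(m)$, Theorem~\ref{B} applies.
\end{proof}

\end{document}
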